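\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FK}[1]{\det\nolimits_{\mathcal{R}(#1)}}
\DeclareMathOperator{\rk}{rk}

\title[Determinant approximation for invertible operators]{Determinant approximation fails for\\ invertible operators and cofinal chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L10, 20C07, 22E40}
\keywords{approximation, Fuglede--Kadison determinant, spectral gap, lattice}

\begin{document}

\begin{abstract}
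Kammeyer disproved the determinant approximation conjecture with a non-invertible operator over the Heisenberg group and a chain of finite \(3\)-group quotients. We show that the conjecture remains false if the operator is invertible and the chain is cofinal among all finite index subgroups. Counterexamples exist over every non-abelian free group of finite rank and over the fundamental group of every closed hyperbolic surface or \(3\)-manifold. In the positive direction, we prove the conjecture along all chains for the second differential of a cocompact higher rank lattice, and for all differentials of a finite aspherical complex whose fundamental group has an infinite amenable normal subgroup.
\end{abstract}

\maketitle

\section{Introduction}

This article asks how much of the following conjecture can be saved after Kammeyer's recent counterexample~\cite{Kam}. The group \(G\) is always countable. A \emph{residual chain} in \(G\) is a descending sequence of finite index normal subgroups with trivial intersection. It is \emph{cofinal} if every finite index subgroup contains one of its terms. We write \(R_A\) for right multiplication by a matrix \(A\) on the appropriate power of \(\ell^2G\).

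\begin{conjecture}\label{conj}
For every residual chain \((G_i)\) in \(G\) and every matrix \(A\) over \(\Q G\), the reductions \(A_i\) over \(\Q(G/G_i)\) satisfy
\[ \lim_{i\to\infty}\FK{G/G_i}R_{A_i}=\FK{G}R_A. \]
\end{conjecture}

The operator in~\cite{Kam} has zero in its spectrum, and the chain sees only finite \(3\)-groups. This suggests two repairs: to assume that \(R_A\) is invertible, or to assume that the chain is cofinal. Our main result shows that the two assumptions together do not suffice.

Let \(F\) be the free group on \(a,b,r,s,t\). For an integer \(c\ge2\), put
\begin{equation}\label{eq:A}
A=\begin{pmatrix}\Delta^+&b&0\\0&c-a&1\\0&0&\Delta^-\end{pmatrix},
\qquad
\begin{aligned}
\Delta^+&=4-r-r^{-1}-t-t^{-1},\\
\Delta^-&=4-s-s^{-1}-t-t^{-1}.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:main}
Let \(G\) be a finitely generated residually finite group which
\begin{enumerate}
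\item[(i)] maps onto a free group of rank five, or
\item[(ii)] is torsion-free, non-elementary hyperbolic, and virtually special.
\end{enumerate}
There is an embedding \(F\le G\) with the following property. For every \(c\ge2\), the operator \(R_A\) is invertible on \((\ell^2G)^3\), and there is a cofinal residual chain \((G_i)_{i\ge1}\) such that
\[ \FK{G/G_i}R_{A_i}\le1728\,c^{397/400}\quad\text{for all }i,
\qquad \FK{G}R_A\ge\frac c4. \]
\end{theorem}

The ratio of the two bounds tends to zero as \(c\to\infty\), and it is less than \(\frac14\) for \(c=2^{2000}\). Case (ii) includes the non-abelian free groups of finite rank, the fundamental groups of closed hyperbolic surfaces and \(3\)-manifolds~\cite{Agol}, and the torsion-free cocompact arithmetic lattices of simplest type in \(\operatorname{SO}(n,1)\)~\cite{BHW}.

The reductions in Theorem~\ref{thm:main} have kernels. Over a specially constructed group, we can avoid kernels and also make the failure almost total.

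\begin{theorem}\label{thm:nonsingular}
For every \(\varepsilon>0\) there are a three-generator group \(G\), a residual chain \((G_i)\), and an element \(f\in\Z G\) such that \(R_f\) and all \(R_{f_i}\) are invertible and
\[ \FK{G/G_i}R_{f_i}\le1+\varepsilon\quad\text{for all }i,\qquad \FK{G}R_f\ge2. \]
\end{theorem}

So a positive result needs more than a spectral gap on \(\ell^2G\). We prove one for matrices of topological origin.

\begin{theorem}\label{thm:positive}
Let \(k\ge0\) and let \(X\) be a \(k\)-connected free \(G\)-CW complex with cocompact \((k+1)\)-skeleton. Suppose that
\begin{enumerate}
\item[(a)] \(G\) has an infinite amenable normal subgroup, or
\item[(b)] \(k\le1\) and \(G\) is a cocompact lattice in the isometry group of a symmetric space of noncompact type and rank at least two.
\end{enumerate}
Then Conjecture~\ref{conj} holds for the cellular differential \(d_{k+1}\) of \(X\) along every residual chain.
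\end{theorem}

\subsection{Motivation for the results}

If \(\mu\) is the spectral measure of \(|R_A|\) with respect to the von Neumann trace, then
\[ \log\FK{G}R_A=\int_{(0,\infty)}\log\lambda\;\mathrm d\mu(\lambda). \]
For finite \(G\), the determinant is the \(|G|\)-th root of the product \(\det'R_A\) of the nonzero singular values. Along a residual chain, the spectral measures converge weakly and
\begin{equation}\label{eq:upper}
\limsup_{i\to\infty}\FK{G/G_i}R_{A_i}\le\FK{G}R_A,
\end{equation}
see \cite[Propositions~5.16 and~5.47]{KamBook}. Conjecture~\ref{conj} is therefore a statement about very small singular values of the \(R_{A_i}\). Theorem~\ref{thm:main} shows that these can matter even though \(R_A\) has no spectrum near zero.

In topology, one wants to approximate \(\ell^2\)-torsion. L\"uck conjectured in \cite[Conjecture~1.11.(1)]{Lueck} that
\[ \lim_{i\to\infty}\frac{\rho^{(2)}(\{1\}\curvearrowright G_i\backslash X)}{[G:G_i]}=\rho^{(2)}(X) \]
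for free cocompact \(G\)-CW complexes \(X\). This is false in general~\cite{Kam}. Theorem~\ref{thm:positive} proves it, one differential at a time, whenever \(X\) is contractible and \(G\) has an infinite amenable normal subgroup.

In arithmetic, the conjecture of Bergeron and Venkatesh~\cite{BV} led Kammeyer to ask what happens for lattices in semisimple Lie groups. Theorem~\ref{thm:main} gives a negative answer for many lattices of rank one, among them all closed arithmetic hyperbolic \(3\)-manifold groups. Theorem~\ref{thm:positive} gives a partial positive answer in higher rank. For instance, applying it to a smooth triangulation and to the dual cell structure shows that all four differentials of a closed orientable quotient of \(\mathbb H^2\times\mathbb H^2\) satisfy Conjecture~\ref{conj}.

In dynamics, consider the action of \(G\) on the dual of \(\Z G/\Z Gf\), with \(f\) as in Theorem~\ref{thm:nonsingular}. Its sofic entropy is at least \(\log2\) by a theorem of Hayes~\cite{Hayes}. Yet \(G_i\) has at most \((1+\varepsilon)^{[G:G_i]}\) fixed points.

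Two problems are not settled here. We do not decide Conjecture~\ref{conj} for \(\Z^d\). Nor do we decide the Bergeron--Venkatesh conjecture, which concerns congruence chains and particular differentials.

\subsection{History of the problem}

Conjecture~\ref{conj} goes back to L\"uck \cite[Question~13.52]{LueckBook}, and we refer to~\cite{Kam} for a full account. Deninger and Schmidt proved it for units of \(\ell^1G\) \cite[Theorem~6.1]{DS}, and Kerr and Li for units of the full group \(C^*\)-algebra \cite[Theorem~7.3]{KL}. For amenable groups, the latter condition is the same as invertibility of \(R_A\). The case of invertible \(R_A\) over other groups is pointed out in \cite[Section~1.2]{Kam} and left open there. Theorems~\ref{thm:main} and~\ref{thm:nonsingular} settle it: the full \(C^*\)-algebra cannot be replaced by the reduced one.

There was also reason to hope that cofinality would help. Dimitrov~\cite{Dim} proved determinant approximation for integer Laurent polynomials along the subgroups \(N\Z^d\), hence along a cofinal chain in \(\Z^d\). For virtually RFRS groups, normalized Betti numbers over any field converge along the directed set of all finite covers \cite[Corollary~A.1]{Chen}.

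The case \(k=0\) of Theorem~\ref{thm:positive} is contained in Lyons' theorem on spanning trees~\cite{Lyons}. L\"uck~\cite{Lueck} obtained approximation results in the presence of circle actions or elementary amenable normal subgroups. Sparse models of finite covers were used to bound homology torsion by Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau~\cite{ABFG} and by Slutsky~\cite{Slu}. Our random construction in higher rank is a discrete version of Slutsky's. We pass from sparse models to determinants by counting approximate solutions modulo the integers, a method familiar from entropy theory~\cite{Hayes}.

\subsection{Background on the counterexample}

Think of \(a\) as a step in time and of \(c-a\) as a bundle of parallel wires on which a signal decays by the factor \(c\) in each step. The Laplacians \(\Delta^\pm\) are invertible on \(\ell^2F\), but they have small kernels in finite quotients. The kernel of \(\Delta^+\) feeds signals into the wires and the kernel of \(\Delta^-\) absorbs them. We choose a quotient in which these sources and sinks appear at independent random times with equal frequency.

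Sources and sinks are rare, so one might expect them to have no effect. However, \(\det'\) is computed from minors of maximal rank, and this forces almost every source to be connected to a sink, however distant. The number of signals in transit then performs a random walk, like the length of a critically loaded queue. It occupies a fixed proportion of the wires, regardless of how rare the sources are. Each occupied wire segment costs the determinant a factor \(c\).

Lamplighter type constructions of operators with many small singular values appear in the work of Grabowski~\cite{Gra}, and Kotowski and Vir\'ag~\cite{KV} use random walk fluctuations for this purpose. The proof of Theorem~\ref{thm:nonsingular} takes from~\cite{Kam} the idea of adding the identity to an almost nilpotent element in the sense of Boschheidgen~\cite{Bos}.

\subsection{Outline of the article}

Sections~\ref{sec:finite} and~\ref{sec:infinite} contain the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:nonsingular} is proved in Section~\ref{sec:nonsingular} and Theorem~\ref{thm:positive} in Section~\ref{sec:positive}. We use throughout that the Fuglede--Kadison determinant does not change under induction from a subgroup \cite[Theorem~3.14]{LueckBook}.

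\section{The finite determinants}\label{sec:finite}

Our goal in this section is the following estimate. We write \(A_N\) for the reduction of~\eqref{eq:A} modulo \(N\).

\begin{proposition}\label{prop:free}
Every finite index subgroup \(N_0\le F\) contains a finite index normal subgroup \(N\) of \(F\) with
\[ \FK{F/N}R_{A_N}\le1728\,c^{397/400}. \]
\end{proposition}

After shrinking \(N_0\), we may assume that it is normal, that it is invariant under the automorphism exchanging \(r\) and \(s\), and that \(t\) has order at least \(40\) in \(P=F/N_0\). The images \(L^+\) of \(\langle r,t\rangle\) and \(L^-\) of \(\langle s,t\rangle\) in \(P\) then have the same order \(d\ge40\). Write \(|P|=md\) and fix a prime \(p\) not dividing \(|P|\). Two further integers \(n,q\ge2\) will be chosen later.

Let \(\Omega=P\times\Z/n\Z\) and call \(P\times\{j\}\) the \emph{\(j\)-th layer}. We map \(F\) to \(\Omega\) by the quotient map and the exponent sum of \(a\), and we let \(F\) act on \(\Omega\) by right multiplication. Consider the finite abelian group
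\[ \Theta=\mu_p^{\Z/n\Z}\times\mu_p^{\Z/n\Z}\times\mu_q^{\Omega}\times\mu_q^{\Omega}, \]
where \(\mu_p\) and \(\mu_q\) are groups of complex roots of unity. An element \(\omega=(\zeta^+,\zeta^-,\alpha,\beta)\) of \(\Theta\) defines a unitary right representation \(\pi_\omega\) of \(F\) on \(\CC^\Omega\). For \(v\) in the \(j\)-th layer, it is given by
\begin{gather*}
e_va=\alpha_ve_{va},\qquad e_vb=\beta_ve_{vb},\\
e_vr=\zeta_j^+e_{vr},\qquad e_vs=\zeta_j^-e_{vs},\qquad e_vt=e_{vt}.
\end{gather*}
We set \(N=\bigcap_\omega\ker\pi_\omega\). This is a finite index normal subgroup contained in \(N_0\). Let \(\E\) denote the average over \(\omega\in\Theta\).

\begin{proposition}\label{prop:average}
We have \(\log\FK{F/N}R_{A_N}=|\Omega|^{-1}\,\E\log\det'\pi_\omega(A)\).
\end{proposition}

\begin{proof}
If \(g\in F\) has nontrivial image in \(\Omega\), then \(\pi_\omega(g)\) has trace zero. Otherwise \(\pi_\omega(g)\) is diagonal and each diagonal entry, as a function of \(\omega\), is a character of \(\Theta\). Left translations of \(\Omega\) commute with \(F\) and permute the layers. They induce automorphisms of \(\Theta\) which permute these characters transitively. So either all the characters are trivial and \(g\in N\), or they all have average zero. Hence \(|\Omega|^{-1}\E\operatorname{tr}\pi_\omega\) is the indicator function of \(N\), which is the von Neumann trace of \(F/N\). Applying this to the powers of \(AA^*\), we see that the corresponding spectral measures agree.
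\end{proof}

Let \(\xi_j^\pm=1\) if \(\zeta_j^\pm=1\) and \(\xi_j^\pm=0\) otherwise. The random variables \(\xi_j=\xi_j^+-\xi_j^-\) are independent and symmetric, with values in \(\{0,\pm1\}\) and variance \(\sigma^2=2(p-1)/p^2\). Put \(n^\pm=\sum_j\xi_j^\pm\). A \emph{source} is an \(L^+\)-orbit in a layer with \(\xi_j^+=1\), and a \emph{sink} is an \(L^-\)-orbit in a layer with \(\xi_j^-=1\). There are \(mn^+\) sources and \(mn^-\) sinks, each with \(d\) elements.

The operator \(\pi_\omega(\Delta^+)\) preserves the layers, and its kernel consists of the vectors fixed by \(r\) and \(t\). If \(\xi_j^+=0\), then \(r^{|P|}\) acts on the \(j\)-th layer as a scalar different from one. So the indicator functions of the sources form a basis of the kernel. Likewise, those of the sinks form a basis of \(\ker\pi_\omega(\Delta^-)\). Let \(K\) be the matrix with entries
\[ K_{UV}=\langle\mathbf 1_U\,b\,(c-a)^{-1},\mathbf 1_V\rangle, \]
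computed in \(\pi_\omega\), where \(U\) is a source and \(V\) is a sink. We define the \emph{loss} by
\[ \Lambda=mn^++mn^--2\rk K. \]
A vector \((x,y,z)\) is killed by \(\pi_\omega(A)\) if and only if
\[ x\Delta^+=0,\qquad y=-xb(c-a)^{-1},\qquad z\Delta^-=-y. \]
The last equation is solvable exactly when \(y\) is orthogonal to \(\ker\pi_\omega(\Delta^-)\). So the nullity of \(\pi_\omega(A)\) is \(\nu=mn^+-\rk K+mn^-\), that is,
\begin{equation}\label{eq:nullity}
2\nu=mn^++mn^-+\Lambda.
\end{equation}

\begin{proposition}\label{prop:loss}
If \(n\) is sufficiently large, and \(q\) is sufficiently large depending on \(n\), then \(\E\Lambda\le2\sigma^2mn/d\).
\end{proposition}

\begin{proof}
We first match layers. Run a queue, initially empty, through the times \(j=0,\dots,n-1\). At time \(j\), a customer arrives if \(\xi_j^+=1\), and afterwards the oldest customer leaves if \(\xi_j^-=1\). If the length of the queue plus \(\xi_j\) would lie outside \(\{0,\dots,d-1\}\), we instead do nothing and call the step \emph{rejected}. The length is an irreducible Markov chain with symmetric transition matrix, so its stationary distribution is uniform. In that distribution a step is rejected with probability \(\sigma^2/d\). Thus the number \(R\) of rejected steps satisfies \(\E R/n\to\sigma^2/d\), and for large \(n\) we have
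\begin{equation}\label{eq:rejections}
\E R+d\le\tfrac32\,\sigma^2n/d.
\end{equation}
Each customer who leaves determines a time interval \([j,j']\) with \(\xi_j^+=\xi_{j'}^-=1\). These intervals have distinct left ends and distinct right ends, and no time lies in more than \(d\) of them. Their number \(u\) satisfies \(n^++n^--2u\le R+d\).

Next we find disjoint paths. Form an acyclic directed graph whose vertices are the sources, the points of \(\Omega\), and the sinks. Its edges are
\begin{itemize}
\item \(U\to vb\), of weight \(\beta_v\), for each source \(U\) and \(v\in U\);
\item \(v\to va\), of weight \(\alpha_v/c\), for each \(v\) outside the layer \(n-1\);
\item \(v\to V\), of weight \(1/c\), for each sink \(V\) and \(v\in V\).
\end{itemize}
For each interval \([j,j']\) and each \(v\) in the \(j\)-th layer, send a flow of size \(1/d\) from the source containing \(v\) through \(vb,vba,\dots,vba^{j'-j}\) to the sink containing the last point. No vertex carries more than one unit, and the total flow is \(mu\). So every vertex set meeting all paths from sources to sinks has at least \(mu\) elements. By Menger's theorem there are \(mu\) vertex-disjoint such paths.

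Keep \(\zeta^\pm\) fixed and consider the minor of \(K\) indexed by the ends of these paths. It is a rational function of the \(\alpha_v\) and \(\beta_v\) with no poles on the closed unit polydisc. Setting \(\alpha_v=0\) on the layer \(n-1\) turns \(K\) into the matrix of weighted path sums of our graph. By Lindstr\"om's lemma~\cite{Lin}, the minor then equals the signed sum of the weights of all vertex-disjoint path systems between the chosen sources and sinks. Different systems have different monomials as weights. Indeed, the variables \(\beta_v\) record the first edges, and a path at \(v\) continues to \(va\) if \(\alpha_v\) occurs and otherwise ends in the unique sink containing \(v\). So the minor is a nonzero rational function.

A fixed nonzero polynomial vanishes on a proportion \(O(1/q)\) of the points with coordinates in \(\mu_q\), and there are only finitely many \(\zeta^\pm\). Hence, with probability tending to one as \(q\to\infty\), we have \(\rk K\ge mu\) and thus \(\Lambda\le m(R+d)\). Since always \(\Lambda\le2mn\), the claim follows from~\eqref{eq:rejections}.
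\end{proof}

We now show that a small loss forces heavy use of the wires. For an integer \(1\le T\le n\), set
\[ \Phi=m\sum_{j\in\Z/n\Z}\max\{0,\xi_{j+1}+\dots+\xi_{j+T}\}-T\Lambda. \]

\begin{proposition}\label{prop:minors}
For every \(\omega\), we have \(\det'\pi_\omega(A)\le1728^{|\Omega|}\,c^{|\Omega|-\Phi}\).
\end{proposition}

\begin{proof}
The rows and columns of \(\pi_\omega(A)\) are indexed by \(\{1,2,3\}\times\Omega\), so each has a type and a layer. By the Cauchy--Binet formula, \((\det'\pi_\omega(A))^2\) is the sum of the squared absolute values of the minors of size \(3|\Omega|-\nu\). There are at most \(64^{|\Omega|}\) of them. It therefore suffices to bound each by \(216^{|\Omega|}c^{|\Omega|-\Phi}\).

Take a nonzero minor of this size. Suppose it omits \(x_j\) columns and \(y_j\) rows of the \(j\)-th layer. The columns of type one in this layer are supported in the block \(\Delta^+\), which has corank \(m\xi_j^+\) there. Hence \(x_j\ge m\xi_j^+\). The rows of type three show in the same way that \(z_j=y_j-m\xi_j^-\) is nonnegative. Since \(\sum x_j=\sum y_j=\nu\), Equation~\eqref{eq:nullity} gives \(\sum_jz_j\le\Lambda\).

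Now take a nonzero term in the Leibniz expansion of the minor. The only nonzero entries joining different layers are the entries \(-\alpha_v\) in row \((2,v)\) and column \((2,va)\). Let \(f_j\) be the number of these which the term uses with \(v\) in the \(j\)-th layer. Comparing the numbers of rows and columns used in that layer, we get
\[ f_j-f_{j-1}=x_j-y_j\ge m\xi_j-z_j. \]
All \(f_j\) are nonnegative, so
\[ f_{j+T}\ge m\max\{0,\xi_{j+1}+\dots+\xi_{j+T}\}-(z_{j+1}+\dots+z_{j+T}). \]
Summing over \(j\) yields \(\sum_jf_j\ge\Phi\). Of the \(|\Omega|\) rows of type two, at most \(|\Omega|-\Phi\) can therefore contribute their diagonal entry \(c\) to the term.

If we replace these entries by one, the absolute row sums of the three types are at most \(9\), \(3\) and \(8\). The absolute values of all terms then add up to at most \(216^{|\Omega|}\). This gives the required bound.
\end{proof}

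\begin{proof}[Proof of Proposition~\ref{prop:free}]
As \(d\ge40\) and \(\sigma\le1\), there is an integer \(T\) for which \(\tau=\sigma\sqrt T\) lies in \([\frac d{20},\frac{3d}{40}]\). Choose \(n\ge T\) and \(q\) as in Proposition~\ref{prop:loss}. The sum \(S=\xi_1+\dots+\xi_T\) satisfies \(\E S^2=\tau^2\) and \(\E S^4\le\tau^2+3\tau^4\le4\tau^4\). By symmetry and H\"older's inequality,
\[ \E\max\{0,S\}=\frac12\,\E|S|\ge\frac{(\E S^2)^{3/2}}{2(\E S^4)^{1/2}}\ge\frac\tau4. \]
Since \(|\Omega|=mdn\), it follows that
\[ \frac{\E\Phi}{|\Omega|}\ge\frac\tau{4d}-\frac{2\tau^2}{d^2}\ge\frac3{400}. \]
Propositions~\ref{prop:average} and~\ref{prop:minors} complete the proof.
\end{proof}

\section{The infinite determinant and the ambient group}\label{sec:infinite}

By Kesten's theorem~\cite{Kes}, the spectra of \(\Delta^+\) and \(\Delta^-\) on \(\ell^2F\) are bounded below by \(4-2\sqrt3>\frac12\). The operator \(R_{c-a}\) is invertible, and its determinant is the Mahler measure \(c\) of the polynomial \(c-a\). As \(A\) is triangular, \(R_A\) is invertible and
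\[ \FK{F}R_A=c\cdot\FK{F}R_{\Delta^+}\cdot\FK{F}R_{\Delta^-}\ge\frac c4 \]
by \cite[Theorem~3.14]{LueckBook}. Both conclusions persist in any group containing \(F\). It remains to extend the finite quotients.

\begin{proposition}\label{prop:extension}
Let \(G\) be as in Theorem~\ref{thm:main}. There are an embedding \(F\le G\) and a finite index subgroup \(\dot F\le F\) such that every finite index normal subgroup \(N\) of \(F\) contained in \(\dot F\) has the form \(F\cap\widetilde N\), with \(\widetilde N\) normal of finite index in \(G\).
\end{proposition}

\begin{proof}
In case (i), split the epimorphism \(G\to F\) and let \(\widetilde N\) be the preimage of \(N\).

In case (ii), we can embed \(F\) as a malnormal quasiconvex subgroup, see~\cite{Kap} for rank two and \cite[Theorem~6.14]{DGO} for arbitrary rank. Wise's malnormal special quotient theorem, as stated in~\cite{AGM}, provides a finite index subgroup \(\dot F\le F\) such that \(\overline G=G/\langle\!\langle N\rangle\!\rangle\) is virtually special for all finite index normal subgroups \(N\) of \(F\) inside \(\dot F\). In particular, \(\overline G\) is residually finite. The Dehn filling theorem \cite[Theorem~1.1]{Osin} says that \(F/N\to\overline G\) is injective once \(N\) avoids a certain finite subset of \(F\setminus\{1\}\). We ensure this by shrinking \(\dot F\). Then the finite group \(F/N\) embeds in a finite quotient of \(\overline G\). Let \(\widetilde N\) be the kernel of the map from \(G\) to this quotient.
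\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(U\) be a finite index normal subgroup of \(G\). Apply Proposition~\ref{prop:free} to \(N_0=\dot F\cap U\), and extend the resulting \(N\) to \(\widetilde N\). The subgroup \(U'=U\cap\widetilde N\) meets \(F\) in \(N\). So the determinant of \(A\) over \(G/U'\) equals the one over \(F/N\), which is at most \(1728\,c^{397/400}\).

Since \(G\) is finitely generated, we can list its finite index normal subgroups as \(U_1,U_2,\dots\). Starting from \(G_0=G\), put \(G_i=(G_{i-1}\cap U_i)'\). This chain is cofinal, and its intersection is trivial because \(G\) is residually finite.
\end{proof}

\section{Failure with invertible reductions}\label{sec:nonsingular}

We turn to Theorem~\ref{thm:nonsingular}. Choose \(0<\eta<1\) with \(49^\eta\le1+\varepsilon\). Let \(L_1,L_2,\dots\) be finite quotients of the free group \(\langle s,t\rangle\) whose kernels intersect trivially. Pick pairwise coprime integers \(n_j\) with
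\[ (1-|L_j|^{-1})^{n_j}\le2^{-j}\eta. \]
In the wreath product \(W_j=L_j\wr\Z/n_j\Z\), let \(a\) be the shift and let \(s,t\) lie in the copy of \(L_j\) at position zero. Let \(G\le\prod_jW_j\) be generated by the three diagonal elements \(a,s,t\). The kernels \(G_i\) of the projections to \(P_i=W_1\times\dots\times W_i\) form a residual chain. We set
\[ \Delta=4-s-s^{-1}-t-t^{-1},\qquad f=1-6a\Delta. \]

The subgroup \(\langle s,t\rangle\) of \(G\) is free of rank two. So by Kesten's theorem, \(R_{6a\Delta}\) has an inverse of norm at most \(\frac13\). Hence \(R_f\) has an inverse of norm at most \(\frac12\), and \(\FK{G}R_f\ge2\).

We may compute the finite determinant over \(P_i\). There the matrix of \(f\) is congruent to the identity modulo two, so it is invertible. Let \(D=\prod_{j\le i}L_j^{n_j}\) be the base group, and let \(e_{j,l}\in\CC D\) be the average over the copy of \(L_j\) at position \(l\in\Z/n_j\Z\). These are central projections in \(\CC D\), independent with respect to the trace, and \(e_{j,l}\) has trace \(|L_j|^{-1}\). Thus
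\[ e=\prod_{j\le i}\Bigl(1-\prod_l(1-e_{j,l})\Bigr) \]
is a central projection in \(\CC P_i\) of trace at least \(1-\eta\).

Put \(n=n_1\cdots n_i\) and \(e_0=e_{1,0}\cdots e_{i,0}\). By the Chinese remainder theorem, \(e\) is the supremum of the projections \(a^{-l}e_0a^l\) for \(0\le l<n\). As \(\Delta e_0=0\), each of them annihilates one factor, and commutes with all the others, in the product
\[ a^{-n}(a\Delta)^n=(a^{-(n-1)}\Delta a^{n-1})\cdots(a^{-1}\Delta a)\,\Delta. \]
Hence \((a\Delta)^ne=0\), and \(f\) is unipotent on \(e\,\CC P_i\). On the complementary summand, which has relative dimension at most \(\eta\), its norm is at most \(49\). This gives \(\FK{G/G_i}R_{f_i}\le49^\eta\le1+\varepsilon\) and proves the theorem.

\section{Approximation for differentials}\label{sec:positive}

Fix a residual chain and put \(V_i=[G:G_i]\). Theorem~\ref{thm:positive} follows from the two propositions of this section, which concern the following property. We let \(G\), and any map \(G\to G\), act on tuples entrywise.

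\begin{definition}
The chain is \emph{\(k\)-collapsible} if for every finite \(\mathcal S\subset G^{k+1}\) and every \(\eta>0\) there is a finite set \(D\subset G\) with the following property. For all large \(i\), there is a left \(G_i\)-equivariant map \(\phi\colon G\to G\) such that \(\phi(g)\in gD\) for all \(g\) and \(\phi(G\mathcal S)\) consists of at most \(\eta V_i\) orbits under \(G_i\).
\end{definition}

\begin{proposition}
Let \(X\) be a \(k\)-connected free \(G\)-CW complex with cocompact \((k+1)\)-skeleton. Then \(d_{k+1}\) satisfies Conjecture~\ref{conj} along every \(k\)-collapsible chain.
\end{proposition}

\begin{proof}
Let \(m\) and \(m'\) be the numbers of orbits of \(k\)-cells and \((k+1)\)-cells. Let \(B_i\) be the coboundary operator on real \(k\)-cochains of \(G_i\backslash X\). It is an integer matrix, the transpose of the reduction of \(d_{k+1}\), and \(\|B_i\|\le C\) for some \(C\ge2\) independent of \(i\). We give cochains the Euclidean norm divided by \(\sqrt{V_i}\). Fix \(0<\varepsilon<1\).

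\emph{Step 1.} We claim that there is \(0<\delta\le\varepsilon\) such that, for all large \(i\), the set \(\{x:\|B_ix\|\le\delta\}\) splits into at most \(e^{\varepsilon V_i}\) classes, where any \(x,x'\) in the same class satisfy
\begin{equation}\label{eq:classes}
x-x'=w+z+y,\qquad w\text{ integral},\quad B_iz=0,\quad\|y\|\le\varepsilon.
\end{equation}

Since \(X\) is \(k\)-connected, in degrees at most \(k+1\) there are \(G\)-equivariant augmentation preserving chain maps \(\alpha\) from \(C_*(X)\) to the homogeneous bar resolution \(\Z[G^{*+1}]\), and \(\beta\) in the other direction. In degrees at most \(k\), we have \(\mathrm{id}-\beta\alpha=dh_0+h_0d\) with \(h_0\) equivariant. Choose \(\ell\) and a finite set \(\mathcal S\) such that \(\alpha\) maps each \(k\)-cell to a signed sum of at most \(\ell\) tuples in \(G\mathcal S\). Take an integer \(M\ge\max\{2,2\ell\sqrt m/\varepsilon\}\), and apply collapsibility with \(\eta=\varepsilon/\log M\) to get \(D\) and \(\phi\).

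The prism operator
\[ \Pi(g_0,\dots,g_j)=\sum_{l=0}^j(-1)^l(g_0,\dots,g_l,\phi(g_l),\dots,\phi(g_j)) \]
is a chain homotopy from the identity to \(\phi_*\). So \(h=h_0-\beta\Pi\alpha\) is \(G_i\)-equivariant and satisfies \(\mathrm{id}-\beta\phi_*\alpha=dh+hd\) in degree \(k\). For a fixed cell \(e\) and varying \(g\in G\), the chains \(g^{-1}h(ge)\) lie in a finite set which depends on \(D\) but not on \(i\) or \(\phi\). Hence \(h\) acts on \(G_i\)-invariant cochains with norm at most some \(C_D\ge1\) independent of \(i\). Put \(\delta=\varepsilon/(4C_D)\).

Divide \(\R/\Z\) into \(M\) equal arcs. Classify the cochains \(x\) by the arcs containing the numbers \(x(\beta\theta)\) for \(\theta\in\phi(G\mathcal S)\). There are at most \(M^{\eta V_i}=e^{\varepsilon V_i}\) classes. For the difference \(u\) of two cochains in one class, we have
\[ u=u\circ\beta\phi_*\alpha+(B_iu)\circ h+(u\circ h)\circ d. \]
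The first term is within \(\ell\sqrt m/M\le\varepsilon/2\) of an integral cochain. The second has norm at most \(2\delta C_D=\varepsilon/2\), and the third is a cocycle. This proves the claim.

\emph{Step 2.} Let \(0<\lambda<1\) and let \(s_1,\dots,s_J\) be the singular values of \(B_i\) in \((0,\lambda]\). As \((\det'B_i)^2\) is a positive integer, we have \(J\le mV_i\log C/\log(1/\lambda)\). Let \(E\) be the span of the corresponding singular vectors and let \(\pi\) be the orthogonal projection to \(E\). We estimate the volume of the ellipsoid
\[ \mathcal E=\{x\in E:\|B_ix\|\le\delta\}, \]
whose semi-axes are \(\delta/s_j\).

Fix \(x'\in\mathcal E\) and let \(x\in\mathcal E\) be in the same class. By~\eqref{eq:classes}, the point \(x\) is within \(\varepsilon\) of \(x'+\pi w\). Since \(\pi\) kills \(\ker B_i\), the vector \(\pi w\) is determined by \(B_iw\), which is integral and has norm at most \(2\delta+C\varepsilon\le2C\varepsilon\). The number of such integral vectors is at most
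\[ \varepsilon^{-4C^2\varepsilon^2V_i}\Bigl(\sum_{l\in\Z}\varepsilon^{l^2}\Bigr)^{m'V_i}=e^{\kappa(\varepsilon)V_i}, \]
where \(\kappa(\varepsilon)\to0\) as \(\varepsilon\to0\). So \(\mathcal E\) is covered by at most \(e^{(\varepsilon+\kappa(\varepsilon))V_i}\) balls in \(E\) of radius \(\varepsilon\). Comparing volumes, we obtain for all large \(i\)
\[ \frac1{V_i}\sum_{j=1}^J\log\frac1{s_j}\le\varepsilon+\kappa(\varepsilon)+\frac{m\log C\,\log(\varepsilon/\delta)}{\log(1/\lambda)}. \]

Choose \(\lambda\) not to be an atom of the spectral measure \(\mu\) of \(|d_{k+1}^{(2)}|\). By weak convergence, the contribution of the singular values above \(\lambda\) to \(V_i^{-1}\log\det'B_i\) tends to \(\int_{(\lambda,\infty)}\log\,\mathrm d\mu\), which is at least \(\log\FK{G}d^{(2)}_{k+1}\). Letting first \(\lambda\) and then \(\varepsilon\) tend to zero gives
\[ \liminf_{i\to\infty}V_i^{-1}\log\det{}'B_i\ge\log\FK{G}d^{(2)}_{k+1}. \]
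Together with~\eqref{eq:upper}, this proves the proposition.
\end{proof}

\begin{proposition}
Under either assumption of Theorem~\ref{thm:positive}, every residual chain is \(k\)-collapsible.
\end{proposition}

\begin{proof}
(a) Let \(H\) be the infinite amenable normal subgroup and let \(S\subset G\) be the set of entries of tuples in \(\mathcal S\). Given \(\gamma>0\), choose a finite set \(E\subset H\) with \(|E|\ge1/\gamma\). By a theorem of Weiss (\cite{Weiss}, see also \cite[Section~5]{DS}), the subgroups in a residual chain of an amenable group have transversals forming a F{\o}lner sequence. So there are \(j\) and a transversal \(Y\) for \(H\cap G_j\) in \(H\) such that
\[ ys^{-1}es\in Y\quad\text{for all }s\in S,\ e\in E \]
holds for all but at most \(\gamma|Y|/|S|\) elements \(y\in Y\).

Let \(Z\) be a transversal for \(G_jH\) in \(G\). Every \(g\in G\) is uniquely a product \(g'zy\) with \(g'\in G_j\), \(z\in Z\), \(y\in Y\). Put \(\phi(g)=g'z\in gY^{-1}\). This map is \(G_i\)-equivariant for \(i\ge j\). Since \(ges=gs(s^{-1}es)\), all but at most \(\gamma V_i\) cosets \(G_ig\) satisfy \(\phi(ges)=\phi(gs)\) for all \(e\in E\) and \(s\in S\). For large \(i\), the set \(E\) injects into \(G/G_i\). Then, for each \(\theta\in\mathcal S\), the fiber of the map \(G_ig\mapsto G_i\phi(g\theta)\) through such a coset has at least \(|E|\) elements. So \(\phi(G\mathcal S)\) has at most \(2\gamma|\mathcal S|V_i\) orbits.

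(b) It suffices to treat \(k=1\), as the case \(k=0\) follows by considering pairs \((s,s)\). Pull back the metric of the symmetric space to \(G\) by an orbit map. Let \(v(R)\) be the number of elements in a ball of radius \(R\), and let \(\varrho\ge2\) be the rank. Cocompactness and the volume asymptotics for balls (\cite{Kni}, see also \cite[Lemma~2.1]{Slu}) give
\[ v(R)\asymp R^{(\varrho-1)/2}e^{hR}\qquad(R\to\infty) \]
for some \(h>0\). Let \(R_0\) bound the distance between the two entries of any pair in \(\mathcal S\).

Fix \(L>0\), take \(R\) with \(p=L/v(R)\le1\), and let \(i\) be so large that balls of radius \(2R+R_0\) inject into \(G/G_i\). Mark each coset of \(G_i\) independently with probability \(p\). Choose \(\phi(g)\) equivariantly to be a marked element within distance \(R\) of \(g\). If there is none, which happens with probability at most \(e^{-L}\), put \(\phi(g)=g\).

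The expected number of orbits of pairs in \(G\mathcal S\) with an entry of the latter kind is at most \(2|\mathcal S|e^{-L}V_i\). Every other pair is sent to a pair of marked elements at distance at most \(2R+R_0\). Hence the expected number of orbits in \(\phi(G\mathcal S)\) is at most
\[ \bigl(2|\mathcal S|e^{-L}+p+p^2v(2R+R_0)\bigr)V_i. \]
For fixed \(L\), we have \(p\to0\) and \(p^2v(2R+R_0)=O(R^{-(\varrho-1)/2})\) as \(R\to\infty\). Choosing first \(L\) and then \(R\) large makes the expectation at most \(\eta V_i\), so a suitable marking exists.
\end{proof}

\end{document}
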